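\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Lg}{\mathcal L}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\lap}{\lessapprox}
\newcommand{\step}[1]{\smallskip\noindent\textit{Step #1)}\ }

\title{Global Stability and Phase Mixing in the Mean for the Einstein--Vlasov System near Schwarzschild Spacetime}
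\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the massive Einstein--Vlasov system in spherical symmetry, for all compactly supported data of size $\e$ in $L^\infty$ outside a Schwarzschild black hole. The particles may be bound, plunge or escape, and no derivative of the data has to be small. We prove that the solution is global and stays within $O(\e)$ of Schwarzschild, and that phase mixing acts at all times. On every time interval of length $1/\e$, however late, the root mean square distance from the metric to the family of static solutions is $O(\e^{3/2})$ up to logarithms. The static solution is found by averaging the matter over orbits, and it stays accurate for times almost as long as $\e^{-2}$. Earlier results stop before the echo time $1/\e$. We do not prove convergence as $t\to\infty$. The proof uses a smoothing estimate along the nonlinear trajectories, a corrected particle energy that gains one derivative, and the monotonicity of the radial period on all bound orbits.
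\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Einstein--Vlasov system}
A gas of massive particles that interact only through gravity is modelled by a spacetime $(\mathcal M,g)$ and a density $f\ge0$ on its mass shell. The density is constant along timelike geodesics, and its second moments are the source of the Einstein equations. Schwarzschild spacetime is a solution with $f=0$. We ask what becomes of its small perturbations.

Matter on the bound geodesics of Schwarzschild does not disperse, and there are static shells arbitrarily close to the vacuum solution \cite{Rei94,Jab21}. The question is therefore whether phase mixing drives a solution towards the family of static solutions. Eo \cite{Eo26} proved that it does for $t\le\e^{-1}(\log1/\e)^{-2}$. His data are spherically symmetric, have size $\e$ in $C^{N+1}$ with $N\ge6$, and are supported on a certain subset of the bound orbits. Nonlinear echoes become strong at time $1/\e$, and the method gives no information after that.

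In this paper we prove a phase mixing estimate that holds for all time and for all small spherically symmetric data.

\subsection{Spherical symmetry and Schwarzschild coordinates}
We write $g=-e^{2\mu}dt^2+e^{2\lambda}dr^2+r^2g_{\mathbb S^2}$ and $f=f(t,r,w,\ell)$. Here $w$ is the radial momentum and $\ell$ is the squared angular momentum. Put $\gamma=\sqrt{1+w^2+\ell/r^2}$. The Vlasov equation says that $f$ is constant along
\begin{equation}\label{char}
\dot r=e^{\mu-\lambda}\frac w\gamma,\qquad
\dot w=-w\,\partial_t\lambda-e^{\mu-\lambda}\Big(\gamma\,\partial_r\mu-\frac{\ell}{r^3\gamma}\Big),\qquad\dot\ell=0.
\end{equation}
Define the Hawking mass $M$ by $e^{-2\lambda}=1-2M/r$. The Einstein equations reduce to
\begin{gather}
\partial_rM=4\pi r^2\rho,\quad \partial_tM=-4\pi r^2e^{\mu-\lambda}j,\quad
\partial_r\mu=e^{2\lambda}\Big(\frac M{r^2}+4\pi rp\Big),\quad\mu(t,\infty)=0,\label{field}\\
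(\rho,j,p)=\frac\pi{r^2}\iint\Big(\gamma,\,w,\,\frac{w^2}\gamma\Big)f\,dw\,d\ell.\label{mom}
\end{gather}
In particular,
\begin{equation}\label{sum}
\partial_t\lambda=-4\pi re^{\lambda+\mu}j,\qquad\partial_r(\lambda+\mu)=4\pi re^{2\lambda}(\rho+p).
\end{equation}

\subsection{The object we perturb}
The background has mass $1$, so $e^{2\mu_0}=e^{-2\lambda_0}=1-2/r$. Fix $r_0\in(2,3)$ and a compact set $\Kc\subset\{r>r_0,\ w\in\RR,\ \ell\ge0\}$. Every compact subset of the exterior phase space is allowed for a suitable $r_0$.

A particle that crosses $r=r_0$ inwards is inside the photon sphere and does not come back. We therefore solve the system in $r\ge r_0$, with $f=0$ for $r=r_0$, $w>0$. The mass of the black hole together with the captured matter is $m(t)=M(t,r_0)$, and $m(0)=1$.

With $u=1/r$, the Schwarzschild energy $E$ of a particle satisfies
\[
E=e^{\mu_0}\gamma,\qquad H:=E^2=v^2+V(u),\qquad v=e^{\mu_0}w,\qquad V(u)=(1-2u)(1+\ell u^2).
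\]
For $\ell>12$, the potential $V$ has a local minimum $V_c$ at $u_c$ and a local maximum $V_b$ at $u_b>u_c$. The \emph{bound} orbits are those with $u<u_b$ and $H<\min(1,V_b)$.

Let $\e$ be the size of the data and $\Lg=\log(1/\e)$. For a function $G$ on phase space, let $\av G(z)$ be the time average of $G$ along the Schwarzschild orbit through $z$ if that orbit is bound and $H\le\min(1,V_b)-\e\Lg$. Set $\av G(z)=0$ otherwise.

Given a solution and a time $t_0$, let
\[
F=\av{e^{\lambda-\lambda_0}f}(t_0),
\]
and let $\bar\rho,\bar p$ be the moments \eqref{mom} of $F$. The linearized static metric of the shell $F$ around a black hole of mass $m(t)$ is
\begin{equation}\label{bar}
\bar\lambda=\lambda_0+\frac{1}{r-2}\Big(m(t)-1+\int_{r_0}^r4\pi s^2\bar\rho\,ds\Big),\qquad
\bar\mu=-\bar\lambda-\int_r^\infty4\pi se^{2\lambda_0}(\bar\rho+\bar p)\,ds.
\end{equation}
By a \emph{static solution} we mean a time-independent solution of \eqref{char}--\eqref{mom} with $C^1$ metric and bounded, compactly supported $f\ge0$, which is Schwarzschild for $r\le3$.

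\subsection{Nonlinear stability statement}
Below, $\|\cdot\|_\infty$ is the supremum over $r\ge r_0$.

\begin{thm}\label{main}
There are $\e_0,C>0$, depending only on $r_0$ and $\Kc$, with the following property. Let $f_{\rm in}\in C^1$ be supported in $\Kc$, with $0\le f_{\rm in}\le\e\le\e_0$.
\begin{enumerate}
\item (Global existence and orbital stability) There is a regular solution on $\{t\ge0,\ r\ge r_0\}$ with data $f_{\rm in}$. Its momenta are bounded by $C$, the mass $m(t)$ is nondecreasing with $m(t)\le1+C\e$, and
\[
r|\lambda-\lambda_0|+r|\mu-\mu_0|+r^2(\rho+|j|+p)\le C\e .
\]
\item (Phase mixing at all times) For every $t_0\ge0$ and $\tau>0$,
\begin{equation}\label{mix}
\int_{t_0}^{t_0+\tau}\big\|(\lambda,\mu)(t)-(\bar\lambda,\bar\mu)(t)\big\|_\infty^2\,dt\le C\Lg^C\e^2(1+\e\tau)^2 .
\end{equation}
For $a\in C^1_c$, the same bound holds with the integrand $|\iiint a\,(f(t)-F)\,dr\,dw\,d\ell|^2$ and a constant depending also on $a$.
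\item (The approximation is nearly an exact static solution) For all $t_0$ and $t$, there is a static solution $(\lambda^*,\mu^*,f^*)$ with black hole mass $m(t)$ such that
\[
\|(\lambda^*,\mu^*)-(\bar\lambda,\bar\mu)(t)\|_\infty\le C\Lg\e^{3/2}.
\]
\item (No accretion for large angular momentum) If $\Kc\subset\{r>4,\ \ell>16,\ H\le1\}$, then no particle ever reaches $r=4$. The region $r\le4$ is exactly Schwarzschild of mass $1$, and the event horizon of the continued solution is $r=2$.
\end{enumerate}
\end{thm}

Let $\dist(g(t),\mathfrak S)$ be the distance in $\|\cdot\|_\infty$ from $(\lambda,\mu)(t)$ to the set $\mathfrak S$ of metrics of static solutions.

\begin{cor}\label{cor}
For every $t_0\ge0$ and $\tau>0$,
\[
\frac1\tau\int_{t_0}^{t_0+\tau}\dist(g(t),\mathfrak S)^2\,dt\le C\Lg^C\Big(\frac{\e^2}\tau+\e^3\Big).
\]
\end{cor}

\begin{rmk}[The time scales]
The distance to Schwarzschild is in general of order $\e$, and so is the initial distance to $\mathfrak S$. Corollary~\ref{cor} says that the metric is at most $\e^{3/2-\delta}$ away from $\mathfrak S$ outside a set of times of upper density $C\Lg^C\e^{2\delta}$. Thus echoes may recur, but they cannot undo the mixing.

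Dividing \eqref{mix} by $\tau$ gives a mean square error of order $\e^2(\tau^{-1}+\e^2\tau)$, up to logarithms. This is $o(\e^2)$ for $\Lg^C\ll\tau\ll\e^{-2}\Lg^{-C}$. With $t_0=0$, the shell predicted by the linear theory therefore describes the solution almost up to the square of the echo time.
\end{rmk}

\begin{rmk}[What is not proved]
We do not prove that the metric converges as $t\to\infty$, and we do not prove that the term $\e^3$ is optimal. Convergence is not expected under a smallness condition in $L^\infty$ alone. For the periodic Vlasov--Poisson system, undamped waves exist arbitrarily close to equilibrium in low regularity \cite{LZ11}. For smooth data and $t\le\e^{-1}\Lg^{-2}$, the pointwise decay rates of \cite{Eo26} are stronger than \eqref{mix}.
\end{rmk}

\begin{rmk}[The support]
The support in \cite{Eo26} is a compact part of the region in (4). It avoids the circular orbits, and two derivatives of the orbital frequency must have a sign on it. Here the support may contain circular orbits, the innermost stable orbit, separatrices and parabolic orbits. The first sign condition, monotonicity of the period in the energy, is proved for all bound orbits in Proposition~\ref{period}. The second is not needed.
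\end{rmk}

\subsection{Ideas of proof}
\subsubsection{Smoothing in place of decay}
A moment of $f$, tested against a function $\psi(t,r)$, is the average over particles of the integral of $\psi$ along their trajectories. On Schwarzschild orbits, the oscillating part of this integral is controlled by the $L^2_t$ norm of $\psi$, independently of the length of the time interval. This is a smoothing estimate in the sense of Kato \cite{Kat66}. It uses no derivative of $f$.

\subsubsection{Nonlinear trajectories}
A true trajectory is close to a Schwarzschild orbit run with a drifting clock. If the energy of the particle oscillates by $D$ during a time $\tau$, the drift is about $D\tau$. We show that the smoothing estimate survives with a loss $(1+\tau\Dc)^{1/2}$, where $\Dc$ is the \emph{mean} of $D$ over the particles. Only the mean is needed, so the few particles that are accelerated by resonances do no harm. The argument combines dyadic telescoping, as in Young's integral \cite{You36}, with the Rademacher--Menshov treatment of maximal partial sums.

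\subsubsection{Closing the estimate}
The change of energy of a particle is itself an integral of the field along its trajectory. Using the smoothing estimate twice gives $\Dc\lesssim\e(1+\tau\Dc)$ up to logarithms, which closes for $\tau$ almost $1/\e$. The constants depend only on quantities that are controlled for all time, so the argument can be restarted at any $t_0$.

Each of the two uses costs half a derivative. We recover the full derivative by correcting the particle energy. The idea of trading pointwise matter terms along characteristics for integrated ones goes back to \cite{RRS95,And10}.

\subsubsection{Degenerate orbits}
Near separatrices and parabolic orbits the period is very sensitive to the energy, so the clock drifts quickly. The same sensitivity makes the mixing faster. The two effects cancel, up to logarithms.

\subsection{Related works}
\subsubsection{Einstein--Vlasov near a black hole}
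The closest work is \cite{Eo26}. Completeness of null infinity in spherical symmetry follows from the soft arguments of \cite{Daf05,DR05}, which do not describe the asymptotics. Dispersive regimes are treated in \cite{Vel22}. Linear stability of small static shells is proved in \cite{GRS25}, and phase mixing on a fixed background is studied in \cite{RS18,RS20}.

\subsubsection{Nonlinear phase mixing}
On the torus, Landau damping holds for all time for analytic and Gevrey data \cite{MV11,BMM16}, while echoes obstruct the Sobolev theory \cite{Bed21}. For trapped particles, Chaturvedi--Luk \cite{CL24} treat the Kepler problem and Faou--Rousset--Seetohul \cite{FRS26} treat the Vlasov--HMF model. Both results hold for times at most of order $1/\e$. Time-averaged damping for a linearized gravitational problem appears in \cite{HRSS23}.

\subsection{Outline of paper}
\textbf{Section~\ref{s2}} contains the local theory and the study of the period function. \textbf{Section~\ref{s3}} proves the linear estimate. In \textbf{Section~\ref{s4}} we introduce the corrected energy and prove global existence. The main estimate along trajectories is in \textbf{Section~\ref{s5}}. We apply it to the densities in \textbf{Section~\ref{s6}}, and we finish the proof in \textbf{Section~\ref{s7}}.

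\section{Setup and Preliminaries}\label{s2}

\subsection{Notation}
We take $\e$ small. Constants depend only on $r_0$, $\Kc$ and the weights $a,b$ introduced below. We write $A\lesssim B$ for $A\le CB$, $A\approx B$ for $A\lesssim B\lesssim A$, and
\[
A\lap B\quad\text{for}\quad A\le C\Lg^CB .
\]
Put $x=\log r$ and $\beta=w/\gamma$. Choose $\ell_1\ge17$ and $H_1$ such that $\Kc\subset\{\ell\le\ell_1,\ H\le H_1\}$ and $H_1\ge1+V(u)$ for $0\le u\le\frac12$, $\ell\le\ell_1$. We work in
\[
\Zc=\{r\ge r_0,\ \ell\le\ell_1,\ H\le2H_1\},
\]
where $E\approx\gamma\approx1$ and $|w|\lesssim1$.

Let $X_0$ be the vector field \eqref{char} of Schwarzschild, and let $\phi_s$ be its flow. Then
\begin{equation}\label{X0}
X_0u=-\alpha v,\qquad X_0v=\tfrac12\alpha V'(u),\qquad\alpha=u^2(1-2u)/E\approx u^2 .
\end{equation}
The flow preserves $d\vol=4\pi^2e^{\lambda_0}dr\,dw\,d\ell=4\pi^2ds\,dE\,d\ell$. The operator $\av\cdot$ is an orthogonal projection in $L^2(d\vol)$.

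A \emph{weight} is a function of $(x,w,\ell)$ that is bounded and Lipschitz for $r\ge r_0$ and bounded $w,\ell$. In the variables $(x,w)$, the field $rX_0$ has smooth coefficients with bounded derivatives.

\subsection{Local existence}
We use the following result.

\begin{thm}[Rein--Rendall \cite{RR92}]\label{RR}
Let $f_{\rm in}\ge0$ be spherically symmetric, $C^1$ and compactly supported on $\RR^3\times\RR^3$. Assume that $M(r)=\int_0^r4\pi s^2\rho\,ds$ satisfies $2M<r$. Then \eqref{char}--\eqref{mom} has a unique regular solution on $r\ge0$. It extends as long as $\gamma$ stays bounded on the support of $f$.
\end{thm}

Since $\lambda+\mu\le0$, we have $|\dot\gamma|\le\gamma(|\partial_t\lambda|+e^{\mu-\lambda}\partial_r\mu)\le C(\sup\gamma)^5$. So the lifespan is bounded below in terms of $\|f_{\rm in}\|_{L^\infty}$ and the size of the support.

\begin{lem}\label{local}
The problem in $r\ge r_0$ has a regular solution, which continues as long as the support of $f$ stays in $\Zc$.
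\end{lem}
\begin{proof}
We advance in steps. Suppose the solution has been constructed up to time $t_1$, and that $f(t_1)$ is also defined slightly inside $r_0$, where it is supported in $w\le0$. The total mass is conserved and $m$ is nondecreasing, so $m(t_1)=1+O(\e)$.

Cut off $f(t_1)$ in a thin layer inside $r_0$. Add an auxiliary shell of fixed profile, supported in a fixed interval $[r_1,r_2]\subset(2,r_0)$, with the amplitude that gives $M(t_1,r_0)=m(t_1)$. Theorem~\ref{RR} gives a solution for a time $\delta$ that is uniform for bounded $t_1$.

Coordinate speeds are at most $1$. For small $\delta$, no particle can therefore travel from $r_2$ to $r_3=(r_2+r_0)/2$, or from $r_3$ to $r_0$. On $[r_3,r_0]$ we have $M\ge1-O(\e)$, so $3M>r$. By \eqref{char} and \eqref{field}, $\dot w<0$ there whenever $w=0$. Hence no particle enters $r\ge r_0$ from inside. The restriction to $r\ge r_0$ continues our solution, and the assumption holds again at time $t_1+\delta$.
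\end{proof}

\subsection{Critical energies}
Let $\Cc_\ell=\{1,V_c,V_b\}$ for $\ell>12$, and $\Cc_\ell=\{1,V(\frac16)\}$ for $\ell\le12$. Put
\[
\Bc_\eta=\{z\in\Zc:\ \dist(H,\Cc_\ell)\le\eta\ \text{ or }\ |\ell-12|\le\eta\}.
\]
For $\ell>12$ we set $\kappa=\frac12\sqrt{1-12/\ell}$. Then $u_c=\frac16-\frac\kappa3$, $u_b=\frac16+\frac\kappa3$ and $\kappa^2\approx\ell-12$.

\begin{lem}\label{crit}
For $0\le u\le\frac12$, $|H|\lesssim1$ and $\eta\ge\e$,
\begin{gather}
V'(u)^2\gtrsim|\ell-12|\dist(V(u),\Cc_\ell),\label{c1}\\
\int_0^{1/2}\frac{du}{|H-V|^{1/2}}\lesssim|\ell-12|^{-1/2}\log\Big(2+\frac1{\dist(H,\Cc_\ell)}\Big),\label{c2}\\
\int_{\Bc_\eta}r^{-2}\,d\vol\lap\eta.\label{c3}
\end{gather}
\end{lem}
\begin{proof}
For $\ell\le12$ we have $-V'=\frac{12-\ell}6+6\ell(u-\frac16)^2$. Thus $|V(u)-V(\frac16)|\le|V'(u)|$, and \eqref{c1} follows. For $\ell>12$ we have $V'=-6\ell(u-u_c)(u-u_b)$. If $u_c$ is the nearer root, then $|u-u_b|\ge\kappa/3$ and $|V-V_c|\lesssim|u-u_c|^2|u-u_b|$. Hence $V'^2\gtrsim\kappa|V-V_c|$. The other case is symmetric.

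For \eqref{c2}, use $V$ as the variable of integration on each interval of monotonicity and apply \eqref{c1}. For \eqref{c3}, note that $r^{-2}d\vol\approx du\,dv\,d\ell$. This bounds the contribution of $|\ell-12|\le\eta$. For the rest, write $dv=dH/(2|H-V|^{1/2})$ and integrate \eqref{c2} in $H$ and $\ell$.
\end{proof}

\subsection{Period function and its monotonicity}
On a bound orbit put
\[
h_c=H-V_c,\qquad h_b=V_b-H,\qquad h_\infty=1-H,\qquad\xi=u-u_c\in(-\tfrac\kappa3,\tfrac{2\kappa}3).
\]
We have
\begin{equation}\label{cubic}
V-V_c=2\ell\xi^2(\kappa-\xi),\qquad V_b-V=2\ell(\tfrac{2\kappa}3-\xi)^2(\xi+\tfrac\kappa3),\qquad h_c+h_b=\tfrac8{27}\ell\kappa^3 .
\end{equation}
Let $y=\xi\sqrt{2\ell(\kappa-\xi)}$. Its $u$-derivatives satisfy $y'\approx\kappa^{-1/2}(\frac{2\kappa}3-\xi)$ and $|y''|\lesssim\kappa^{-1/2}$. Since $y^2+v^2=h_c$, we can define an angle $\chi$ by $y+iv=\sqrt{h_c}\,e^{i\chi}$. By \eqref{X0},
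\[
X_0\chi=\varpi:=\alpha y'\approx u^2y'.
\]
We use $(\chi,H,\ell)$ as coordinates. Let $T$ be the period, $\Omega=2\pi/T$, and $S=\int_0^Tr^{-2}ds$.

A \emph{cell} is a set of bound orbits defined by confining each of $\kappa,h_c,h_b,h_\infty$ to an interval $[\eta/2,4\eta]$, each with its own dyadic $\eta\ge\e$. There are $O(\Lg^4)$ cells.

\begin{prop}\label{period}
The following hold on all bound orbits in $\Zc$.
\begin{enumerate}
\item If $h_\infty$ is small, then $\kappa\approx h_c\approx1$. For $|\chi|\le\pi$,
\[
y'\approx\kappa^{1/2}(h_b\kappa^{-3}+\chi^2)^{1/2},\qquad u\approx h_\infty+(\pi-|\chi|)^2 .
\]
\item $S\approx\kappa^{-1/2}\log(2+\kappa^3/h_b)$, \ $T\approx S+h_\infty^{-3/2}$, \ and \ $\int_0^Tr^{-1}ds\lesssim S+h_\infty^{-1/2}$.
\item $\partial_HT\gtrsim\Gamma:=\kappa^{-1/2}h_b^{-1}+h_\infty^{-5/2}$.
\item For a given cell and a given $T_0$, the set of $\ell$ for which the cell contains an orbit of period $T_0$ has measure $\lesssim(\kappa h_c)^{1/2}$.
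\end{enumerate}
\end{prop}
\begin{proof}
\step1 For $u\le u_c$ we have $\frac23u\le1-V(u)\le2u$. Hence $u\approx h_\infty$ at $\chi=\pi$, and $h_c+h_\infty=1-V_c\gtrsim1$. With $h_c\lesssim\kappa^3$, this gives the first claim.

For $\cos\chi\le0$ we have $y'\approx\kappa^{1/2}$, so $u-u|_{\chi=\pi}\approx(h_c/\kappa)^{1/2}(1+\cos\chi)$. For $\cos\chi\ge0$ we have $u\approx1$, and \eqref{cubic} gives $\kappa^2y'^2\approx V_b-V=h_b+h_c\sin^2\chi$. This proves (1). Part (2) follows by integrating, with $ds\approx d\chi/(u^2y')$.

\step2 Fix $\ell$ and write
\[
\frac TE=\Theta(h_c)=\int_{-\pi}^\pi G(\sqrt{h_c}\cos\chi)\,d\chi,\qquad G(y)=W(u)\frac{du}{dy},\qquad W=\frac1{u^2}+\frac2u+\frac4{1-2u}.
\]
By the residue formula, the coefficient of $y^{2k}$ in $G$ is the coefficient of $\xi^{2k}$ in $W(u_c+\xi)N(\xi)$, where $N=(2\ell(\kappa-\xi))^{-k-1/2}$. All derivatives of $N$ are positive on $\xi<\kappa$.

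For $n=1,2$, expand $N$ around $\xi=-u_c$ by Taylor's formula with integral remainder. This writes $(u_c+\xi)^{-n}N$ as a positive combination of $(u_c+\xi)^{-1}$ and $(u_c+\xi)^{-2}$, plus a function whose derivatives at $0$ are all positive. The \emph{even} Taylor coefficients at $\xi=0$ of the two powers are positive. So the first two terms of $W$ contribute positively.

The third term contributes at least four times the coefficient of $\xi^{2k}$ in $N$. By Stirling's formula and \eqref{cubic}, the $k$-th Taylor coefficient of $\Theta$ is therefore at least
\[
4(2\ell\kappa)^{-k-1/2}\kappa^{-2k}\binom{3k-1/2}{2k}\int_{-\pi}^\pi\cos^{2k}\chi\,d\chi\approx\frac{\kappa^{-1/2}}{k+1}(V_b-V_c)^{-k}.
\]
The function $\Theta$ is real analytic on the whole range of bound energies. By Pringsheim's theorem its Taylor series converges there. Thus $\Theta$ is increasing and convex, and summing the series gives $\Theta'\gtrsim\kappa^{-1/2}h_b^{-1}$.

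It remains to show $\Theta'\gtrsim h_\infty^{-5/2}$ for small $h_\infty$. By (2),
\[
\Theta(h_c-Ah_\infty)\le C\log(1/h_\infty)+C(Ah_\infty)^{-3/2}\le\tfrac12\Theta(h_c)
\]
if $A$ is a large constant and $h_\infty$ is small enough. Convexity gives $\Theta'(h_c)\ge\Theta(h_c)/(2Ah_\infty)$. This proves (3).

\step3 We have $d\ell\approx\kappa\,d\kappa$, so (4) is trivial unless $h_c\le c\kappa^3$ with $c$ small. On that range, (2) and convexity give $\Theta\approx\kappa^{-1/2}$ and $\Theta'\lesssim\kappa^{-7/2}$. Hence $\log T=\log T_c+O(h_c\kappa^{-3})$, where
\[
T_c=2\pi u_c^{-3/2}(2\kappa)^{-1/2}
\]
is the period at $h_c=0$. Now $\partial_\kappa^2\log T_c\ge\frac12\kappa^{-2}$. So the admissible values of $\kappa$ form a set of measure $\lesssim\kappa(h_c\kappa^{-3})^{1/2}$, which proves (4).
\end{proof}

On a cell, $T$, $S$ and $\Gamma$ are constant up to bounded factors. So are $u$, $y'$ and $\varpi$ at fixed $\chi$. In estimates we use the same letters for representative values. Proposition~\ref{period} gives
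\begin{equation}\label{cellb}
S\lap\kappa^{-1/2},\qquad T/\Gamma\lap h_\infty,\qquad(\kappa h_c)^{1/2}\lesssim\kappa^2 .
\end{equation}

\section{Linear Estimates}\label{s3}

Let $1\le\Lambda\le1/\e$. A function of $x\in\RR$ is \emph{$\Lambda$-limited} if its Fourier transform is supported in $[-2\Lambda,2\Lambda]$. A \emph{test function} is
\[
\Psi(t,z)=r^{-1}b(z)\,\psi(t,x),
\]
where $b$ is a weight and $\psi\in L^2_{t,x}$ is real and $\Lambda$-limited in $x$. Unmarked norms of functions of $x$ are $L^2$ norms. A \emph{ray} is a segment in a cell on which $\chi$ and $\ell$ are fixed.

\begin{lem}\label{half}
Let $\varphi$ be real and $\Lambda$-limited, and let $\Phi=r^{-1}b\,\varphi(x)$. For a curve $c$ from $z$ to $z'$ with fixed $\ell$, put
\[
\mathfrak m(c)=\int_c|\varphi\varphi'|\,|dx|+\|\varphi\|_{L^\infty}^2\int_c(|dx|+|dw|).
\]
Then $|\Phi(z)-\Phi(z')|^2\lesssim(r^{-2}+r'^{-2})\,\mathfrak m(c)$. If $c$ is a ray, or one period of an orbit in a cell, then $\mathfrak m(c)\lap\Lambda\|\varphi\|^2$.
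\end{lem}
\begin{proof}
Real numbers satisfy $(A-B)^2\le2\big|A|A|-B|B|\big|$. Hence $|\varphi(x)-\varphi(x')|^2\le4\int_c|\varphi\varphi'||dx|$. The difference of the values of $b/r$ is $\lesssim(r^{-1}+r'^{-1})\min(1,|x-x'|+|w-w'|)$, and $\min(1,A)^2\le A$. This gives the first bound.

On the stated curves, $x$ has at most two monotone pieces and ranges over an interval of length $O(\Lg)$. Also $w$ has bounded variation. Finally, $\int|\varphi\varphi'|dx+\|\varphi\|_{L^\infty}^2\lesssim\Lambda\|\varphi\|^2$.
\end{proof}

Fix a cell $\Oc$. Expand $\Psi(t,\phi_sz)$ in the Fourier modes $e^{ik\Omega s}$. For dyadic $K\ge1$, let $\Psi_K$ be the part with $K\le|k|<2K$, and put $\omega=K/T$. For an interval $J$ with left endpoint $t_J$, define
\[
Y_J(z)=\int_J\Psi_K(t,\phi_{t-t_J}z)\,dt,\qquad
Y_J^*(z)=|Y_J(z)|+\sup_{|s|\le1/\omega}\omega^{-1}|X_0Y_J(\phi_sz)|.
\]

\begin{prop}\label{linear}
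For every interval $J$,
\[
\int_\Oc(Y_J^*)^2\,d\vol\lap\Lambda\,\mathcal N\,\|\psi\|_{L^2(J\times\RR)}^2,\qquad
\mathcal N=\min\Big\{1,\ \frac{ST(\kappa h_c)^{1/2}}{\omega\Gamma}\Big\}.
\]
\end{prop}
\begin{proof}
Let $\Phi$ be as in Lemma~\ref{half}, and let $\widehat\Phi_k=\int_0^Te^{-ik\Omega s}\Phi(\phi_sz)\,ds$. Shift $s$ by $\delta=\pi/|k\Omega|$ and use the lemma and Cauchy--Schwarz:
\[
|\widehat\Phi_k|\le\frac12\int_0^T|\Phi(\phi_{s+\delta}z)-\Phi(\phi_sz)|\,ds\lesssim\big(S\,\delta\,\mathfrak m(\text{orbit})\big)^{1/2}.
\]
We also have $|\widehat\Phi_k|\lesssim\|\varphi\|_{L^\infty}\int_0^Tr^{-1}ds$. So for $K\le|k|<2K$,
\begin{equation}\label{harm}
|\widehat\Phi_k|^2\lap\Lambda\,\mathcal N_0\|\varphi\|^2,\qquad\mathcal N_0=\min\{S^2+h_\infty^{-1},\ S/\omega\}.
\end{equation}
This extends to complex $\varphi$ by taking real and imaginary parts.

Put $\varphi_\zeta=\int_Je^{i\zeta(t-t_J)}\psi(t,\cdot)\,dt$. The $k$-th Fourier coefficient of $s\mapsto Y_J(\phi_sz)$ is $T^{-1}\widehat\Phi_k$, computed with $\varphi=\varphi_{k\Omega}$. By Parseval's identity and \eqref{harm},
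\[
\int_\Oc|Y_J|^2d\vol\lap\Lambda\mathcal N_0\sum_{K\le|k|<2K}\iint_\Oc\|\varphi_{k\Omega}\|^2\,\frac{dH\,d\ell}T .
\]
By Proposition~\ref{period}(3), we may replace the variable $H$ by $\Omega$, and $dH/T\lesssim(T/\Gamma)\,d\Omega$. By part (4), the $\ell$-integral at fixed $\Omega$ gives a factor $(\kappa h_c)^{1/2}$. By Plancherel's theorem, $\int\|\varphi_{k\Omega}\|^2d\Omega\le2\pi|k|^{-1}\|\psi\|_{L^2(J\times\RR)}^2$, and $\sum|k|^{-1}\lesssim1$. Finally, \eqref{cellb} gives $\mathcal N_0(T/\Gamma)(\kappa h_c)^{1/2}\lap\mathcal N$. This proves the bound for $Y_J$.

On these modes, $\omega^{-1}X_0$ is bounded in $L^2(\Oc)$. The Sobolev inequality on $|s|\le1/\omega$ and the invariance of $d\vol$ then give the bound for $Y_J^*$.
\end{proof}

\section{Global Existence and \emph{a priori} Estimates}\label{s4}

Until the end of Subsection~\ref{trans}, we work on a time interval on which $f$ is supported in $\Zc$.

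\subsection{Pointwise bounds}
The total mass is conserved, $m$ is nondecreasing, and $0\le f\le\e$. So \eqref{field}--\eqref{sum} give
\begin{equation}\label{ptw}
\begin{gathered}
0\le M-1\lesssim\e,\qquad r^2(\rho+|j|+p)\lesssim\e,\\
|\lambda-\lambda_0|+|\mu-\mu_0|+|\partial_t\lambda|+|\partial_r(\lambda-\lambda_0)|+|\partial_r(\mu-\mu_0)|\lesssim\e/r .
\end{gathered}
\end{equation}
Hence $\dot r-X_0r$ and $\dot w-X_0w$ are $O(\e/r)$, and
\begin{equation}\label{true}
\dot u=-u^2e^{\mu-\lambda}v/E=-\alpha v+O(\e u^3),\qquad\dot v=\tfrac12\alpha V'+O(\e u).
\end{equation}

The flow \eqref{char} preserves $e^\lambda dr\,dw\,d\ell$, so it transports the particle measure $d\nu_t=e^{\lambda-\lambda_0}f(t)\,d\vol$. Let $\PP=\e^{-1}\nu_0$, viewed as a measure on trajectories $Z(t)$. Any function of $Z(t)$ is set to zero once the particle has left through $r=r_0$. We will use three facts:
\begin{equation}\label{P}
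\PP\text{ has mass }\lesssim1,\qquad\int G(Z(t))\,d\PP\lesssim\int G\,d\vol\ \ (G\ge0),\qquad\int|\ell-12|^{-1/4}d\PP\lesssim1 .
\end{equation}
The last one holds because $\ell$ is conserved and $\Kc$ is compact.

For a weight $a$ and $n\in\{1,2\}$, define
\[
\sigma_a(t,x)=4\pi^2e^\lambda\iint af\,dw\,d\ell,\qquad
U_{a,n}(t,x)=(\partial_x+n)^{-1}\sigma_a=\int_{r'<r}\Big(\frac{r'}r\Big)^n\frac{a(z')}{r'}\,d\nu_t(z'),
\]
with $\sigma_a=0$ for $r<r_0$. Then $|\sigma_a|+|\partial_xU_{a,n}|\lesssim\e$ and $|U_{a,n}|\lesssim\e/r$. Since $e^{-\lambda_0}\gamma=E$,
\begin{equation}\label{MU}
M=m(t)+rU_{E,1}+O(\e^2).
\end{equation}

\subsection{The corrected energy}
Let $B=r^2U_{w,2}=\int_{r'<r}r'w'\,d\nu_t$, and define
\[
\Ec=\log E-\frac{e^\lambda\beta}{r^2}B-\frac{m(t)-1}{r-2}=\log E+O(\e).
\]

\begin{lem}\label{energy}
Along every trajectory,
\begin{equation}\label{dE}
\dot\Ec=\frac1r\sum_{i=1}^3b_i\,U_i+O(\e^2r^{-2}+\dot m).
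\end{equation}
Here $U_1=U_{E,1}$, $U_2=U_{X_0(rw),1}$ and $U_3=U_{w,2}$, and the $b_i$ are the weights
\[
b_1=-\frac{r\beta}{r-2},\qquad b_2=-e^{\lambda_0}\beta,\qquad b_3=-r^3X_0\big(e^{\lambda_0}\beta r^{-2}\big).
\]
In particular, on any time interval $H$ changes by at most $C\e(1+\int r^{-2}dt)$.
\end{lem}
\begin{proof}
From \eqref{char}, \eqref{field} and \eqref{sum},
\[
\frac d{dt}\log E=-\beta^2\partial_t\lambda-\dot r\,\partial_r(\mu-\mu_0)
=4\pi re^{\lambda+\mu}\beta(\beta j-p)-\frac{(M-1)\dot r}{(r-2M)(r-2)} .
\]
Next, $\partial_rB=4\pi r^3e^\lambda j$. Since $\nu_t$ is transported,
\[
\partial_tB=-4\pi r^3e^\mu p+4\pi r_0^3(e^\mu p)(t,r_0)+\int_{r'<r}(r'w')^{\displaystyle\cdot}\,d\nu_t .
\]
No particle at $r_0$ is outgoing, so $p\le|j|\lesssim\dot m$ there. Also $(rw)^{\displaystyle\cdot}=X_0(rw)+O(\e)$. Along a trajectory we therefore have
\[
\dot B=4\pi r^3e^\mu(\beta j-p)+rU_2+O(\e^2+\dot m).
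\]
The terms containing $\beta j-p$ cancel in $\dot\Ec$. By \eqref{ptw}, $(e^\lambda\beta r^{-2})^{\displaystyle\cdot}=X_0(e^{\lambda_0}\beta r^{-2})+O(\e r^{-3})$, and $|B|\lesssim\e r$. Inserting \eqref{MU} gives \eqref{dE}. The last claim follows from $|U_i|\lesssim\e/r$ and $\int\dot m\,dt\lesssim\e$.
\end{proof}

\subsection{Transient particles}\label{trans}
\begin{lem}\label{transient}
Let $d\ge\e\Lg/2$. Suppose $|H(t)-H(t_0)|\le2d$ on an interval $I$ starting at $t_0$. Suppose also that $Z(t_0)\notin\Bc_{16d}$ and that $Z(t_0)$ is not on a bound orbit. Then $\int_Ir^{-2}dt\lap|\ell-12|^{-1/2}$.
\end{lem}
\begin{proof}
Put $H_0=H(t_0)$. The particle stays in one component $\Uc$ of $\{0<u\le1/r_0:V\le H_0+2d\}$. No value in $\Cc_\ell$ is within $16d$ of $H_0$, and $\Uc$ is not the potential well. Hence $\Uc_1=\Uc\cap\{V\ge H_0-4d\}$ is empty or is a single interval at one end of $\Uc$.

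Outside $\Uc_1$ we have $v^2\ge\frac12(H_0-V)>0$. There $u$ is monotone and $r^{-2}dt\approx|du|/|v|$. So the particle visits $\Uc_1$ at most once, and the time spent outside $\Uc_1$ is controlled by \eqref{c2}.

On $\Uc_1$ we have $u\gtrsim|V-1|\gtrsim d$, and \eqref{c1} gives $|V'|\gtrsim(|\ell-12|d)^{1/2}\gtrsim d$. Moreover $|V'|\ge1$ when $u$ is small. In either case $\e/u\ll|V'|$. By \eqref{true}, $\dot v$ has a fixed sign and $|\dot v|\gtrsim r^{-2}(|\ell-12|d)^{1/2}$. Since $|v|\lesssim d^{1/2}$ on $\Uc_1$, the visit contributes $\lesssim|\ell-12|^{-1/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(1) and (4)}
While $H\ge H_1$ we have $|v|\ge1$. Then $r$ is monotone and $\int r^{-2}dt\lesssim1$. Lemma~\ref{energy} gives $H\le H_1+C\e$, so the support never leaves $\Zc$. Lemma~\ref{local} and \eqref{ptw} prove (1).

Under the assumption of (4), choose a constant $d\in(0,\frac14)$ with $V(\frac14)\ge1+40d$ for all $\ell$ occurring in $\Kc$. This is possible because $V(\frac14)=\frac12+\frac\ell{32}$. If some particle reached $H=1+21d$, there would be an interval on which $H$ goes from $1+20d$ to $1+21d$ and stays between these values. Lemma~\ref{transient} applies there, since $V_c<1$ and $V_b\ge V(\frac14)$. By Lemma~\ref{energy}, the change of $H$ is $\lap\e$, which is a contradiction. So $H<V(\frac14)$ for all time, and $r=4$ is never reached.

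For $r\le4$ we then have $\lambda=\lambda_0$, and $\mu-\mu_0=O(\e)$ depends only on $t$. After a change of the time variable this region is Schwarzschild, and we continue it by the Kruskal extension. Outgoing radial light rays satisfy $dr/dt\gtrsim1$ in $r\ge r_0$. Thus they reach infinity exactly when they start in $r>2$. \qed

\section{Estimates along Nonlinear Trajectories}\label{s5}

For $I=[t_0,t_0+\tau]$ and a particle present at time $t_0$, put
\[
D_I=\e\Lg+\sup_{t\in I}|H(t)-H(t_0)|,\qquad\Dc_I=\int D_I\,d\PP .
\]
The supremum is over the times before the particle leaves. All integrals $d\PP$ in this section are over the particles present at $t_0$.

\begin{prop}\label{core}
Let $\tau\le\e^{-2}$. For every test function $\Psi$,
\[
\int\sup_{t_1\in I}\Big|\int_{t_0}^{t_1}\big[\Psi(t,Z(t))-\av{\Psi(t)}(Z(t_0))\big]dt\Big|\,d\PP
\lap\Lambda^{1/2}(1+\tau\Dc_I)^{1/2}\|\psi\|_{L^2(I\times\RR)} .
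\]
\end{prop}
\begin{proof}
Normalize $\|\psi\|_{L^2(I\times\RR)}=1$ and write $\Dc=\Dc_I$. Recall that $|\Psi|\lesssim r^{-1}\Lambda^{1/2}\|\psi(t)\|$.

\step1 (Classes) Sort the particles by the dyadic $d$ with $d\le D_I<2d$. There are $O(\Lg)$ such values, all at least $\e\Lg/2$. We subdivide further into $O(\Lg^C)$ classes $\Ac$, and it suffices to treat each one. Each class satisfies
\begin{equation}\label{cheb}
\PP(\Ac)\lesssim\min(1,\Dc/d).
\end{equation}
Suppose $G\ge0$ satisfies $\int G(t)^2d\vol\lap d\Lambda\|\psi(t)\|^2$. Then Cauchy--Schwarz, \eqref{P} and \eqref{cheb} give
\begin{equation}\label{crude}
\int_\Ac\int_I\big[G(t,Z(t))+\av{G(t)}(Z(t_0))\big]\,dt\,d\PP\lap(\Lambda\tau\Dc)^{1/2}.
\end{equation}

\step2 (Critical and transient particles) If $Z(t_0)\in\Bc_{16d}$, then the trajectory and the orbit through $Z(t_0)$ both stay in $\Bc_{18d}$. By \eqref{c3}, we can apply \eqref{crude} with $G=|\Psi|\mathbf 1_{\Bc_{18d}}$.

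Suppose next that $Z(t_0)\notin\Bc_{16d}$ is not on a bound orbit. Then the average vanishes, and Lemma~\ref{transient} gives
\begin{equation}\label{once}
\int_I|\Psi(t,Z(t))|\,dt\lesssim\Lambda^{1/2}\Big(\int_Ir^{-2}dt\Big)^{1/2}\lap\Lambda^{1/2}|\ell-12|^{-1/4}.
\end{equation}
This is integrable by \eqref{P}.

\step3 (The angle of a bound particle) The remaining particles start on bound orbits with $h_c,h_b,h_\infty\ge16d$. Sort them by the dyadic sizes of $\kappa,h_c,h_b,h_\infty$ at time $t_0$. For each class there is then a cell $\Oc$ containing all points $(\chi,H,\ell)$ with $|H-H(t_0)|\le2d$. On this cell $\av\cdot$ is the true orbit average. Put
\[
\eta=\min(h_c,h_b,h_\infty)\gtrsim d,\qquad q=(\kappa h_c)^{-1/2}y'^{-2}+u^{-1}.
\]
We claim that on $\Oc$
\begin{equation}\label{q}
q\lesssim\frac1\eta,\qquad|\partial_H\log\varpi|\lesssim q,\qquad\Big|\frac{\dot\chi}\varpi-1\Big|\lesssim\e q,\qquad\int_0^Tq\,ds\lesssim\Big(\frac{\kappa^3}{h_c}\Big)^{1/2}\Gamma .
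\end{equation}
We use Proposition~\ref{period}(1) throughout.

The first bound follows from $y'^2\gtrsim h_b\kappa^{-2}$, $\kappa^3\approx\max(h_c,h_b)$ and $u\gtrsim h_\infty$.

Next, $(\sqrt{h_c}\,uy')^{-1}\lesssim q$. Indeed, where $u\gtrsim1$ we use $\kappa^{1/2}y'\lesssim1$, and where $u$ is small we have $\kappa\approx h_c\approx y'\approx1$. At fixed $\chi$ we have $|\partial_Hu|\le(\sqrt{h_c}\,y')^{-1}$. Together with $|y''|\lesssim\kappa^{-1/2}$, this gives the second bound.

By \eqref{true}, $(y+iv)^{\displaystyle\cdot}=i\varpi(y+iv)+O(\e u)$. So $|\dot\chi-\varpi|\lesssim\e u/\sqrt{h_c}$, which gives the third bound.

For the last bound, write $ds\approx d\chi/(u^2y')$. The region $u\gtrsim1$ contributes
\[
\lesssim(\kappa h_c)^{-1/2}\int y'^{-3}d\chi\lesssim(\kappa h_c)^{-1/2}\kappa^{3/2}h_b^{-1}.
\]
The region of small $u$ contributes $\lesssim\int u^{-3}d\chi\lesssim h_\infty^{-5/2}$. This proves \eqref{q}.

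Since $\e q\lesssim1/\Lg$, we have $\dot\chi\approx\varpi$. So $\chi$ makes $O(1+\tau/T)$ turns during $I$. If $\tau\le T$, then $\int_Ir^{-2}dt+\tau\av{r^{-2}}\lesssim S\lap|\ell-12|^{-1/2}$, and we conclude as in \eqref{once}. From now on assume $\tau\ge T$.

\step4 (Freezing the energy) Let $\theta$ be uniformly distributed on $[-1,1]$, and let $\bar\PP$ be the product of its law with $\PP|_\Ac$. Define
\[
\bar Z(t)=\big(\chi(t),\,H(t_0)+\theta d,\,\ell\big)\in\Oc .
\]
This point moves on a single Schwarzschild orbit, so $\bar Z(t)=\phi_{t-t_0+\varsigma(t)}\bar Z(t_0)$ with $1+\dot\varsigma=\dot\chi/\varpi(\bar Z)$. By \eqref{q}, $|\dot\varsigma|\lesssim dq\lesssim1$. Counting turns gives
\begin{equation}\label{Delta}
\int_I|\dot\varsigma|\,dt\lesssim\Delta:=\frac{d\tau}T\Big(\frac{\kappa^3}{h_c}\Big)^{1/2}\Gamma .
\end{equation}

The random shift $\theta$ ensures that $\bar Z(t)$ has bounded density at \emph{every} time. Indeed, for $G\ge0$ supported in $\Oc$,
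\begin{equation}\label{dens}
\int G(\bar Z(t))\,d\bar\PP\le\int_\Ac\frac1{2d}\int_{|H'-H(t)|\le3d}G(\chi(t),H',\ell)\,dH'\,d\PP\lesssim\int_\Oc G\,d\vol .
\end{equation}
Here we used \eqref{P}, the formula $d\vol\approx d\chi\,dH\,d\ell/\varpi$, and the fact that $\varpi$ is essentially constant on rays.

For $z\in\Oc$ let
\[
G(t,z)=\sup_{z'}|\Psi(t,z')-\Psi(t,z)|+\frac d\eta|\Psi(t,z)|,
\]
where $z'$ runs over the points of the ray through $z$ with $|H'-H|\le3d$. Orbit averages are taken with the normalized measure $d\chi/(T\varpi)$. By \eqref{q}, this measure changes by a factor $1+O(d/\eta)$ between the two orbits. Hence
\[
|\Psi(t,Z(t))-\Psi(t,\bar Z(t))|\le G(t,Z(t)),\qquad
|\av{\Psi(t)}(Z(t_0))-\av{\Psi(t)}(\bar Z(t))|\lesssim\av{G(t)}(Z(t_0)).
\]
Now $r^{-2}d\vol\approx d\chi\,dH\,d\ell/y'$. Apply Lemma~\ref{half} on each ray and integrate in $H$. A given point of the ray is covered by an $H$-interval of length $6d$, and the whole ray has $H$-length $\lesssim\eta$. Therefore
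\[
\int_\Oc G(t)^2d\vol\lap\Big(d+\frac{d^2}\eta\Big)\Lambda\|\psi(t)\|^2S\kappa^2\lap d\Lambda\|\psi(t)\|^2 .
\]
By \eqref{crude}, we may replace the integrand in the proposition by $(\Psi-\av\Psi)(t,\bar Z(t))$ and integrate against $\bar\PP$.

\step5 (Telescoping) We have $\Psi-\av\Psi=\sum_K\Psi_K$ and $|X_0\Psi|\lesssim\Lambda^{3/2}\|\psi(t)\|$. So the blocks with $K>\e^{-20}$ sum to $O(\e^{10}T\Lambda^{3/2}\|\psi(t)\|)$, which is negligible. Fix one of the $O(\Lg)$ remaining blocks. It satisfies $|\Psi_K|+|X_0\Psi_K|\lesssim\e^{-12}\|\psi(t)\|$.

Let $\mathcal J_i$ be the partition of $I$ into $2^i$ equal intervals, for $i\le N$, where $2^{-N}\approx\e^{100}$. For such an interval $J$, put
\[
A_J=Y_J(\bar Z(t_J)),\qquad A_J^*=Y_J^*(\bar Z(t_J)),\qquad\Delta_J=\int_J|\dot\varsigma|\,dt .
\]
Let $J'$ and $J''$ be the left and right halves of $J$. By the definition of $Y_J$,
\[
A_J=A_{J'}+Y_{J''}\big(\phi_{-s}\bar Z(t_{J''})\big),\qquad s=\varsigma(t_{J''})-\varsigma(t_J),\quad|s|\le\Delta_J .
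\]
If $\omega\Delta_J\le1$, then $|A_{J'}+A_{J''}-A_J|\le\omega\Delta_JA_{J''}^*$. Otherwise we use the triangle inequality. In both cases
\begin{equation}\label{sew}
|A_{J'}+A_{J''}-A_J|\le(\omega\Delta_J)^{1/2}\big(A_J^*+A_{J'}^*+A_{J''}^*\big).
\end{equation}

For $J\in\mathcal J_N$, replacing $\int_J\Psi_K(t,\bar Z(t))\,dt$ by $A_J$ costs $O(|J|\e^{-12}\int_J\|\psi(t)\|dt)$. The sum of these errors is $O(\e)$.

Any $[t_0,t_1]\subset I$ is a disjoint union of at most one interval from each $\mathcal J_i$ and a remainder of length at most $2^{-N}\tau$. The remainder contributes $O(\e)$. On each of the other intervals, telescope \eqref{sew} down to generation $N$. Each dyadic interval occurs at most once in these sums. Cauchy--Schwarz in each generation and \eqref{Delta} give
\[
\sup_{t_1\in I}\Big|\int_{t_0}^{t_1}\Psi_K(t,\bar Z(t))\,dt\Big|\lesssim\e+(1+\omega\Delta)^{1/2}\sum_{i\le N}\Big(\sum_{J\in\mathcal J_i}(A_J^*)^2\Big)^{1/2}.
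\]

\step6 (Conclusion) By \eqref{dens} and Proposition~\ref{linear}, $\int\sum_{J\in\mathcal J_i}(A_J^*)^2d\bar\PP\lap\Lambda\mathcal N$ for each $i$. Also $N\lesssim\Lg$. So the $\bar\PP$-integral of the last display is
\[
\lap\e+\big[\Lambda\,\PP(\Ac)(1+\omega\Delta)\mathcal N\big]^{1/2}.
\]
By \eqref{cheb}, \eqref{Delta} and \eqref{cellb},
\[
\PP(\Ac)(1+\omega\Delta)\mathcal N\lesssim1+\frac\Dc d\cdot\frac{d\tau}T\Big(\frac{\kappa^3}{h_c}\Big)^{1/2}\Gamma\cdot\frac{ST(\kappa h_c)^{1/2}}\Gamma=1+\tau\Dc S\kappa^2\lap1+\tau\Dc .
\]
This completes the proof.
\end{proof}

\section{Estimates on the Density Variables}\label{s6}

Fix $I=[t_0,t_0+\tau]$, and let $F$ be the shell defined at time $t_0$. It is even in $w$, bounded by $C\e$, and has total mass $\lesssim\e$. Put
\[
\bar\sigma_a=4\pi^2e^{\lambda_0}\iint aF\,dw\,d\ell,\qquad\bar U_{a,n}=(\partial_x+n)^{-1}\bar\sigma_a .
\]
These obey the same pointwise bounds as $\sigma_a$ and $U_{a,n}$.

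Let $P_\Lambda$, for dyadic $\Lambda\ge1$, be smooth Littlewood--Paley projections in $x$, with $P_1$ containing all low frequencies. The functions $U=U_{a,n}$ and $\bar U=\bar U_{a,n}$ have Lipschitz constant $O(\e)$. Hence
\begin{equation}\label{LP}
U-\bar U=\sum_{\Lambda\le1/\e}P_\Lambda(U-\bar U)+O(\e^2).
\end{equation}

\begin{lem}\label{dual}
For $\tau\le\e^{-2}$ and $\Lambda\le1/\e$,
\[
\|P_\Lambda(U-\bar U)\|_{L^2(I\times\RR)}\lap\e\Lambda^{-1/2}(1+\tau\Dc_I)^{1/2}.
\]
\end{lem}
\begin{proof}
Let $\Psi=r^{-1}a\psi$ be a test function. Since $\av\cdot$ is self-adjoint,
\[
\int_I\int\psi\,(\sigma_a-\bar\sigma_a)\,dx\,dt=\e\int\int_I\big[\Psi(t,Z(t))-\av{\Psi(t)}(Z(t_0))\big]dt\,d\PP .
\]
By Proposition~\ref{core} and duality, $\|P_\Lambda(\sigma_a-\bar\sigma_a)\|_{L^2}\lap\e\Lambda^{1/2}(1+\tau\Dc_I)^{1/2}$. The operator $(\partial_x+n)^{-1}$ gains a factor $\Lambda^{-1}$.
\end{proof}

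\begin{prop}\label{close}
For every interval $I$ of length $\tau$, we have $\Dc_I\lap\e(1+\e\tau)$.
\end{prop}
\begin{proof}
Assume first that $\tau\le1/\e$. We integrate \eqref{dE} from $t_0$ to $t_1\in I$ and insert \eqref{LP}. The error terms in both formulas contribute $O(\e)$.

\step1 (Static parts) We have $\bar U_3=0$, because $F$ is even in $w$. For $i=1,2$ we have $b_i=c_i(r)\dot r+O(\e)$ with $c_i$ bounded, and $|\bar U_i|\lesssim\e/r$. Hence
\[
\int_{t_0}^{t_1}\frac{b_i}r\bar U_i\,dt=\int_{r(t_0)}^{r(t_1)}c_i\bar U_i\,\frac{dr}r+O(\e^2\tau)=O(\e).
\]

\step2 (Orbit averages) Let $\Psi_{i,\Lambda}=r^{-1}b_i\,P_\Lambda(U_i-\bar U_i)$. For $i=1,2$ this is odd in $w$, so $\av{\Psi_{i,\Lambda}}=0$. For $i=3$, we use \eqref{field} and \eqref{ptw} to write
\[
r^2U_3=-\int_{r_0}^rse^{2\lambda-\mu}\partial_tM\,ds=-\partial_t\int_{r_0}^rse^{2\lambda_0-\mu_0}(M-1)\,ds+O(\e^2r).
\]
So $\int_{t_0}^{t_1}U_3(t,x)\,dt=O(\e)$ for every fixed $x$. With \eqref{LP}, this gives
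\[
\int_{t_0}^{t_1}\sum_{\Lambda\le1/\e}\av{\Psi_{3,\Lambda}(t)}(Z(t_0))\,dt=O(\e).
\]

\step3 (Oscillating parts) Apply Proposition~\ref{core} to each $\Psi_{i,\Lambda}$, and then Lemma~\ref{dual}. The factors $\Lambda^{1/2}$ and $\Lambda^{-1/2}$ cancel, and there are $O(\Lg)$ values of $\Lambda$. Since $\Ec=\frac12\log H+O(\e)$, we obtain
\[
\Dc_I\le C_1\Lg^{C_1}\e\,(1+\tau\Dc_I),
\]
with $C_1\ge1$ independent of $t_0$.

The quantity $\Dc_I$ is finite. So $\Dc_I\lap\e$ whenever $\tau\le(2C_1\Lg^{C_1}\e)^{-1}$. A general interval is a union of $\lap1+\e\tau$ such intervals, and $\Dc_I$ is subadditive in $I$.
\end{proof}

Proposition~\ref{close} gives $1+\tau\Dc_I\lap(1+\e\tau)^2$. Combine this with Lemma~\ref{dual}, Bernstein's inequality and \eqref{LP}. For $\tau\le\e^{-2}$ we get
\begin{equation}\label{Ufinal}
\|U_{a,n}-\bar U_{a,n}\|_{L^2(I;L^\infty_x)}\lap\e(1+\e\tau).
\end{equation}

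\section{Estimates on the Metric Components: Proof of the Main Theorem}\label{s7}

Parts (1) and (4) of Theorem~\ref{main} were proved in Section~\ref{s4}.

\begin{proof}[Proof of Theorem \ref{main}(2)]
For $\tau\ge\e^{-2}$ the claim follows from the pointwise bounds, because $\e^2\tau\le\e^4\tau^2$. Let $\tau\le\e^{-2}$. By \eqref{MU} and \eqref{bar},
\[
\lambda-\bar\lambda=\frac r{r-2}\,(U_{E,1}-\bar U_{E,1})+O(\e^2).
\]
Let $a=e^{\lambda_0}(\gamma+w^2/\gamma)$. By \eqref{sum} and \eqref{bar},
\[
(\lambda+\mu)-(\bar\lambda+\bar\mu)=-\int_x^\infty(\sigma_a-\bar\sigma_a)\,dx'+O(\e^2).
\]
We have $\sigma_a-\bar\sigma_a=(\partial_x+1)(U_{a,1}-\bar U_{a,1})$ and $|U_{a,1}|+|\bar U_{a,1}|\lesssim\e/r$. Splitting the integral at $r=1/\e$ shows that the right side is $\lesssim\Lg\|U_{a,1}-\bar U_{a,1}\|_{L^\infty_x}+\e^2$. Now \eqref{mix} follows from \eqref{Ufinal}.

If $a\in C^1_c$ is supported in $r<R$, then
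\[
\int a\,(f(t)-F)\,d\vol=R\,(U_{a,1}-\bar U_{a,1})(t,\log R)+O(\e^2).
\]
So \eqref{Ufinal} gives the second claim as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Regard $F$ as a function of $(E,\ell)$, extended by zero. For small $\delta$, let $\rho(r,\delta)$ and $p(r,\delta)$ be the moments \eqref{mom} of
\[
f_\delta=F(e^\delta E,\ell)\,\mathbf 1_{\{\ell>12,\ u<u_b\}} .
\]
Use $E'=e^\delta E$ as the variable of integration in place of $w$. The only singular factor is $(E'^2-e^{2\delta}V)_+^{-1/2}$. As an element of $L^1(dE')$, it is H\"older continuous of exponent $\frac12$ in $e^{2\delta}V$. Hence both moments are continuous in $(r,\delta)$, and
\begin{equation}\label{hol}
r^2|\rho(r,\delta)-\bar\rho(r)|+r^2|p(r,\delta)-\bar p(r)|\lesssim\e|\delta|^{1/2}.
\end{equation}

Fix $t$. By Peano's theorem we can solve the two radial equations in \eqref{field} outwards from $r_0$, with sources $\rho(r,\mu^*-\mu_0)$ and $p(r,\mu^*-\mu_0)$ and with data $M^*(r_0)=m(t)$, $\mu^*(r_0)=\bar\mu(t,r_0)$. Put $f^*=f_{\mu^*-\mu_0}$.

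Choose a constant $A$ with $|\bar\lambda-\lambda_0|+|\bar\mu-\mu_0|\le A\e/2$. Suppose that $|\lambda^*-\lambda_0|+|\mu^*-\mu_0|\le A\e$ up to some radius. Recall that $F$ is supported in $E^2\le\min(1,V_b)-\e\Lg$, and $\Lg\gg A$. So $f^*$ vanishes near $u=u_b$ and for $r\ge1/\e$.

By \eqref{hol}, the difference between $M^*$ and $m(t)+\int_{r_0}^r4\pi s^2\bar\rho\,ds$ is $O(\e^{3/2}r)$. Hence $\lambda^*-\bar\lambda=O(\e^{3/2})$. By \eqref{sum} and \eqref{hol},
\[
|\partial_r(\lambda^*+\mu^*-\bar\lambda-\bar\mu)|\lesssim\e^{3/2}r^{-1}\mathbf 1_{\{r\le1/\e\}}.
\]
So $\mu^*-\bar\mu=O(\Lg\e^{3/2})$. These bounds improve the assumption, and therefore hold for all $r$.

On $u<u_b$, the density $f^*$ is a function of the conserved quantities $e^{\mu^*}\gamma$ and $\ell$. It vanishes near $u=u_b$, so it is constant along \eqref{char}. It is even in $w$, so $j=0$. It vanishes for $r\le3$, because $u_b<\frac13$. Finally, $\mu^*(\infty)=O(\Lg\e^{3/2})$, and we remove this constant by rescaling time.
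\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Cut the interval into $\lceil\e\tau\rceil$ pieces of length at most $1/\e$. On each piece, use parts (2) and (3) with $t_0$ equal to its left endpoint. The integral of $\dist(g(t),\mathfrak S)^2$ over each piece is $\lap\e^2$. Sum over the pieces and divide by $\tau$.
\end{proof}

\end{document}
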